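\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\Sy}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\Ld}{\Lambda}
\newcommand{\ind}{\mathbf 1}
\newcommand{\wt}{\widetilde}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{Euclidean invariance of all $P(\Phi)_2$ Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

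\begin{abstract}
We study the $P(\Phi)_2$ model on the plane, with any number of components and any polynomial $P$ of degree at least four whose leading part is positive. We prove that every Gibbs measure is invariant under translations, rotations and reflections, and is reflection positive. No growth condition is imposed on the measure, and no smallness or symmetry on $P$. In particular there are no interface states, as in the Aizenman--Higuchi theorem, and every extremal Gibbs measure satisfies the Osterwalder--Schrader axioms.

The starting point is an interior estimate of Keller--Osserman type, which is uniform over all boundary conditions. We combine it with a Mermin--Wagner argument for translations, adapted to the ultraviolet behaviour of the field. We then fold a Gibbs measure along a line and show that the result is again asymptotically Gibbs, which yields reflection invariance and positivity.
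\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the $P(\Phi)_2$ model, whose formal expression is
\begin{equation}\label{formal}
d\mu=\frac1Z\exp\Big(-\int_{\R^2}\Big(\frac12|\nabla\phi|^2+\frac12|\phi|^2+\wick{P(\phi)}\Big)dx\Big)d\phi .
\end{equation}
The field takes values in $\R^N$, $N\ge1$. Throughout, $P$ is a real polynomial on $\R^N$ of degree $p\ge4$ whose homogeneous part of degree $p$ is positive on $\R^N\setminus\{0\}$.

\subsection{Background}

The action in \eqref{formal} is invariant under the isometries of the plane. A measure, however, has to be built from finite volumes with boundary conditions, and these are not invariant. Guerra, Rosen and Simon \cite{GRS75} described the possible equilibrium states by DLR equations, whose solutions are called Gibbs measures. At weak coupling there is only one, under a growth condition \cite{AHZ}, while in general there are several \cite{GJS}. One may then ask whether a Gibbs measure can break a spatial symmetry, for instance by carrying an interface between two phases.

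For the planar Ising model, all Gibbs measures are translation invariant, by the theorem of Aizenman \cite{Aiz} and Higuchi \cite{Hig}. See \cite{CDIV} for Potts models and \cite{DS} for general models at low temperature. The question for the lattice $\varphi^4$ model is Open Problem~3 in \cite{GPPS}. The known proofs use percolation and correlation inequalities, or contour expansions, and none of these is available for a general $P$.

In the continuum there is the further question of rotations, which is needed for relativistic invariance. Euclidean invariance is known for \emph{particular} states. For $N=1$, Fr\"ohlich and Simon \cite{FS} constructed invariant pure states for general $P$. Invariant states have also been obtained from approximations chosen for their symmetry \cite{DDJ,Rot}. Invariance follows as well from uniqueness at high temperature; see \cite{AHZ,BDW}, and \cite{DHYZ} in three dimensions. We know of no result, for translations or for rotations, that covers all Gibbs measures at a point of phase coexistence.

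Our main result, stated precisely in Theorem~\ref{THM:main}, is the following.

\begin{theorem}[Informal statement]
Every Gibbs measure of \eqref{formal} is Euclidean invariant and reflection positive.
\end{theorem}

\subsection{Gaussian free field and Gibbs measures}

Let $L=1-\Delta$ and $G=L^{-1}$. Let $\g$ be the centred Gaussian measure on $\mathcal D'(\R^2;\R^N)$ whose components are independent with covariance $G$. Fix a smooth radial probability density $\rho$ supported in the unit disc, and put $\rho_\eps=\eps^{-2}\rho(\cdot/\eps)$ and $\phi_\eps=\rho_\eps*\phi$ for $0<\eps\le1$. For a bounded Borel set $\Ld$, let
\[
V_{\Ld,\eps}=\int_\Ld\wick{P(\phi_\eps)}\,dx,\qquad V_\Ld=\lim_{\eps\to0}V_{\Ld,\eps},
\]
with Wick ordering relative to $\g$. By Nelson's estimate \cite[Chapter V]{Sim}, both $V_{\Ld,\eps}$ and $e^{-V_{\Ld,\eps}}$ converge in $L^r(\g)$ for all $r<\infty$. The proof uses only hypercontractivity and the bound $\wick{P(\phi_\eps)}\ge-C(1+|\log\eps|)^{p/2}$, so it applies to every $N$.

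For an open set $O$, let $\F_O$ be generated by $\phi(f)$, $f\in C_c^\infty(O)$. For a closed set, we use instead all $f\in H^{-1}$ supported in it; this defines a $\sigma$-algebra up to $\g$-null sets. If $O$ is a disc, a rectangle, a strip or the exterior of one of these, then $\F_O=\F_{\overline O}$ up to $\g$-null sets. The following is the form of the DLR equations used in \cite{GRS75}.

\begin{definition}\label{DEF}
Let $\Ld$ be an open disc or rectangle. A probability measure $\mu$ is \emph{Gibbs in $\Ld$} if
\begin{equation}\label{DLR}
d\mu=\Psi\,e^{-V_\Ld}\,d\g\quad\text{on }\F_\Ld
\end{equation}
for some $\F_{\partial\Ld}$-measurable $\Psi\ge0$. A \emph{Gibbs measure} is a probability measure on $\mathcal D'(\R^2;\R^N)$ which is Gibbs in every disc.
\end{definition}

The function $\Psi$ is the boundary condition, and it is arbitrary.

\subsection{Main results}

Constants depend only on $N$, $P$ and the exponents involved, unless we say otherwise. We write $\mu[F]=\int F\,d\mu$.

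\begin{theorem}[Euclidean invariance]\label{THM:main}
Let $\mu$ be a Gibbs measure.
\begin{enumerate}
\item[(i)] The measure $\mu$ is invariant under $\phi\mapsto\phi\circ\sigma$ for every isometry $\sigma$ of $\R^2$.
\item[(ii)] Let $\theta$ be the reflection in a line. Then $\mu[\overline F\,\theta F]\ge0$ for every bounded measurable function $F$ of the field in one of the two open half-planes.
\item[(iii)] We have $\mu[e^{\phi(f)}]\le C$ for every test function $f$ with $|f|\le1$ supported in a disc of radius one. In particular, $\mu$ is carried by tempered distributions.
\end{enumerate}
\end{theorem}

For translations we have a quantitative statement in finite volume. Let $B_R$ be the open disc of radius $R$ about the origin, $\tau_z$ the translation by $z$, and $\|\cdot\|_O$ the total variation norm on $\F_O$.

\begin{theorem}\label{THM:trans}
Let $r\ge1$, $|z|\le r$ and $R\ge1000r$. If $\mu$ is Gibbs in $B_R$, then
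\[
\|\mu-\tau_z\mu\|_{B_r}\le\frac{C|z|}{\sqrt{\log(R/r)}} .
\]
\end{theorem}

\begin{corollary}\label{COR:main}
{\rm(i)} Suppose that $\mu_n$ is Gibbs in $B_{R_n}$ and $R_n\to\infty$. Then a subsequence converges on every local event to a Gibbs measure.

{\rm(ii)} Extremal Gibbs measures exist. The moments of each of them satisfy all the Osterwalder--Schrader axioms, including clustering.
\end{corollary}

In particular, every infinite-volume limit with periodic boundary conditions is rotation invariant.

\begin{remark}\label{RMK:gauss}
The assumption $p>2$ cannot be dropped. For $P=0$, the shift of $\g$ by any solution of $Lh=0$, such as $e^{x_1}$, is a Gibbs measure. On the lattice, estimates for unbounded spins require a restriction on the size of the boundary data; see \cite{PV}.
\end{remark}

\begin{remark}
We do not count the extremal Gibbs measures, and we do not prove the Markov property for half-planes. Our method uses continuous translations, so it does not apply to the lattice problem of \cite{GPPS}.
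\end{remark}

\subsection{Strategy}

The proof has three parts.

The first follows an idea of Oh, Tolomeo, Tzvetkov and Wang \cite{OTTW}. To construct radial $\Phi^4_d$ measures, they use the Markov property to turn the influence of an uncontrolled region into a boundary value. They then prove bounds which do not depend on that value, because solutions of $\Delta z=z^3$ obey a universal interior bound \cite{Kel,Oss}. We apply this principle with spatial infinity as the uncontrolled region. Proposition~\ref{PROP:KO} shows that, whatever $\Psi$ is, the field inside $\Ld$ is a free field plus a function of uniformly bounded local energy. Our boundary value is a vector-valued distribution rather than a number, so we replace the variational expansion of \cite{OTTW} by a Langevin coupling. The technique for this step comes from \cite{DPD,MW,MoW,GH}.

The second part is a Mermin--Wagner argument. For particle systems in the plane, translation invariance is proved by moving the configuration along a slowly varying vector field \cite{Mer,FP,Ric}. This fails here, since the image of $\g$ under a non-conformal diffeomorphism is singular with respect to $\g$. We correct the vector field by an operator of order zero and finite range, so that it preserves $\g$ up to a smooth quadratic term. The correction also cancels the divergences produced by the Wick ordering. The cost of the deformation is then a sum of $O(R^2)$ local terms, each of size $O(R^{-2})$ by the first part.

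The same deformation would cost $O(R^2)$ for a rotation, so the third part treats reflections instead. The uniform bounds imply that two Gibbs measures have relative entropy of smaller order than the volume. We deduce that one half of a Gibbs measure, glued to its mirror image, is nearly Gibbs across the line of gluing. By Theorem~\ref{THM:trans}, the glued measure is nearly translation invariant, and so it is close to the original one. It is also reflection invariant and reflection positive by construction. The entropy arguments here are modelled on the lattice variational principle \cite[Chapter 15]{Geo}, which was combined with reflection positivity for another purpose in \cite{BK}.

Section~\ref{SEC:pre} collects tools. The three parts are carried out in Sections~\ref{SEC:KO}, \ref{SEC:trans} and \ref{SEC:refl}.

\section{Preliminaries}\label{SEC:pre}

\subsection{Markov property}\label{SUB:Markov}

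We recall standard facts from \cite{GRS75,Sim}. Let $D$ be an open disc or rectangle, and let $G_D$ be the inverse of $L$ in $D$ with Dirichlet conditions. Under $\g$,
\begin{equation}\label{dec}
\phi=h_D(\phi)+X_D,\qquad h_D(\phi)(f)=\phi(f-LG_Df),
\end{equation}
where $G_Df$ is extended by zero. The distribution $f-LG_Df\in H^{-1}$ is supported in $D^c$, and in $\partial D$ if $f$ is supported in $D$. The field $X_D$ has covariance $G_D$ and is independent of $\F_{D^c}$. The fields $X_D$ of disjoint discs are independent. Also, the fields on the two sides of a line are conditionally independent given the field on the line.

Let $\g_D^\phi$ be the law of $h_D(\phi)+X_D$ with $\phi$ frozen, and put
\[
d\mu_D^\phi=Z_D(\phi)^{-1}e^{-V_D}\,d\g_D^\phi .
\]
This is a probability measure for $\g$-almost every $\phi$. If $\mu$ is Gibbs in $\Ld\supset\overline D$, then $\mu_D^\phi$ is the conditional law of the field given its values in $\Ld\setminus D$, and $\mu$ is Gibbs in $D$. Conversely, the average of $\mu_D^\phi$ over any law which is absolutely continuous with respect to $\g$ is Gibbs in $D$.

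An \emph{exterior potential} for $\Ld$ is a function $U$ of finitely many variables $\phi(f_i)$, bounded with all its derivatives, where the test functions $f_i$ are supported outside $\overline\Ld$. The measure
\begin{equation}\label{ext}
Z^{-1}e^{-V_\Ld-U}\,d\g
\end{equation}
is Gibbs in $\Ld$. Any $\Psi$ in \eqref{DLR} is a limit of functions $e^{-U}$ in $L^1(e^{-V_\Ld}d\g)$. Hence every measure which is Gibbs in $\Ld$ is a limit of measures \eqref{ext} in $\|\cdot\|_\Ld$.

Along a fixed sequence $\eps\to0$, the Wick powers $\ind_D\wick{\phi_\eps^\alpha}$ converge in $H^{-1/2}$, $\g$-almost surely. We use this sequence to define $V_D$ pointwise. For $w\in H^1$, polynomials in $\rho_\eps*w$ converge in $H^{1/2}_{\rm loc}$. Thus, for almost every $\phi$ and all $w\in H^1$ at once,
\begin{equation}\label{shift}
V_D(\phi+w)=\sum_\alpha\frac1{\alpha!}\int_D\wick{\phi^\alpha}\,\partial^\alpha P(w)\,dx .
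\end{equation}

\subsection{Estimates for Wick products}

For a random function $y$ on $\R^2$, let $\|y\|_r=(\E\int|y|^r)^{1/r}$, and for $0<s\le1$ let
\[
[y]_{s,r}=\|y\|_r+\sup_{0<|z|\le1}|z|^{-s}\|y(\cdot+z)-y\|_r .
\]
This is non-decreasing in $s$. H\"older's inequality gives
\begin{align}
[y_1y_2]_{s,r}&\le[y_1]_{s,r_1}[y_2]_{s,r_2},&\tfrac1r&=\tfrac1{r_1}+\tfrac1{r_2},\label{prod}\\
[y]_{s,r}&\le C\big(\|y\|_2+\|\nabla y\|_2\big)^s\|y\|_q^{1-s},&\tfrac1r&=\tfrac s2+\tfrac{1-s}q.\label{interp}
\end{align}

\begin{lemma}\label{LEM:pair}
Let $\Xi$ be a locally bounded random function with values in the Wiener chaos of order $m$. Suppose that
\begin{equation}\label{hyp}
\E\Big|\frac1{|I|}\int_I\Xi\Big|^2\le C_0(1+k)^m
\end{equation}
for all dyadic squares $I$ of side $2^{-k}$, $k\ge0$. Let $y$ be a random function on the same probability space, supported in a fixed disc of radius $2$. Then, for $s>0$ and $r>1$,
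\[
\E\Big|\int\Xi\,y\Big|\le C(C_0,m,s,r)\,[y]_{s,r}.
\]
\end{lemma}

\begin{proof}
Let $\mathbb A_k$ denote averaging over the dyadic squares of side $2^{-k}$, with $\mathbb A_{-1}=0$. Then
\[
\int\Xi\,y=\sum_{k\ge0}\int(\mathbb A_k\Xi)(\mathbb A_ky-\mathbb A_{k-1}y),
\]
and all integrands vanish outside a fixed disc $B$ of radius $4$. By hypercontractivity, $\|\ind_B\mathbb A_k\Xi\|_{r'}\le C(1+k)^{m/2}$. By Jensen's inequality, $\|y-\mathbb A_ky\|_r\le C2^{-sk}[y]_{s,r}$. Apply H\"older's inequality and sum over $k$.
\end{proof}

By Wick's theorem, \eqref{hyp} holds for $\Xi=g\,\wick{X_1\cdots X_m}$ when $g$ is deterministic, $|g|\le1$, and the jointly Gaussian fields $X_i$ satisfy
\begin{equation}\label{log}
|\E X_i(x)X_j(x')|\le C\log(2+|x-x'|^{-1}).
\end{equation}

\subsection{Slowly varying operators}\label{SUB:PDO}

Given $R\ge1$, let $\Sy^m$ be the class of operators $a(x,D)$ with scalar symbols satisfying
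\[
|\partial_x^\alpha\partial_\xi^\beta a(x,\xi)|\le C_{\alpha\beta}R^{-|\alpha|}(1+|\xi|)^{m-|\beta|}.
\]
Membership is always understood with constants independent of $R$ and $\eps$. We put $\Sy^{-\infty}=\bigcap_m\Sy^m$. After rescaling $x$, this is the semiclassical calculus with parameter $1/R$. We use the following facts; see \cite[Chapter 9]{Zw} and \cite[Chapter VI]{St}.
\begin{itemize}
\item The classes are stable under adjoints, $\Sy^m\Sy^{m'}\subset\Sy^{m+m'}$, and $[\Sy^m,\Sy^{m'}]\subset R^{-1}\Sy^{m+m'-1}$.
\item Operators in $\Sy^m$ map $H^s$ to $H^{s-m}$. Operators in $\Sy^0$ are bounded on $L^q$, $1<q<\infty$.
\item The kernel of an operator in $\Sy^{-2}$ is bounded by the right-hand side of \eqref{log}.
\item The kernel of an operator in $\Sy^{-\infty}$ equals $(2\pi)^{-2}\int a(x,\xi)\,d\xi$ on the diagonal. This function is $O(1)$ and its gradient is $O(R^{-1})$.
\end{itemize}
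Convolution with $\rho_\eps$ belongs to $\Sy^0$. An operator has \emph{range} $b$ if its kernel vanishes for $|x-x'|>b$.

\section{A priori estimates uniform in the boundary condition}\label{SEC:KO}

Write $\Ld^{(k)}=\{x:\operatorname{dist}(x,\Ld^c)>k\}$.

\begin{proposition}\label{PROP:KO}
Let $\mu$ be Gibbs in $\Ld$. There exist a field $X$ with law $\g$ and a random function $v$ on $\Ld^{(3)}$ such that $X+v$ has law $\mu$ on $\Ld^{(3)}$ and
\begin{equation}\label{KO}
\E\int_{B(x,1)\cap\Ld^{(3)}}\big(|\nabla v|^2+|v|^q\big)\le C_q\qquad\text{for all }x\in\Ld^{(3)},\ 1\le q<\infty.
\end{equation}
Moreover, $\mu[e^{\phi(f)}]\le C$ for test functions $f$ with $|f|\le1$ supported in a disc of radius one inside $\Ld^{(3)}$. The constants do not depend on $\Ld$ or on $\Psi$.
\end{proposition}

\begin{proof}
\emph{Step 1: Approximation.}
Place $\Ld$ in a square torus $\T$ of side at least $10+2\operatorname{diam}\Ld$. Let $\g_\T$ be the periodic free field and $G_\T$ its covariance. On $\F_\Ld$, the measures $\g$ and $\g_\T$ are equivalent, by the Feldman--H\'ajek theorem and the smoothness of $G_\T-G$. Their relative density is $\F_{\partial\Ld}$-measurable, since they have the same conditional law given the boundary; see \cite{GRS76}. As in Subsection~\ref{SUB:Markov}, $\mu$ is therefore a limit in $\|\cdot\|_\Ld$ of measures $Z^{-1}e^{-V_\Ld-U}d\g_\T$ with exterior potentials $U$.

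In this proof we Wick order with respect to $\g_\T$. This changes only the lower order coefficients of $P$, by amounts bounded uniformly in $\T$.

Fix $\T$, $U$ and a test function $f$ with $|f|\le1$. Let $\Pi_n$ be the projection onto frequencies $|\xi|\le n$, and put
\[
d\mu_n=Z_n^{-1}\exp\Big(-\int_\Ld\wick{P(\Pi_n\phi)}-U(\Pi_n\phi)+\phi(\Pi_nf)\Big)d\g_\T .
\]
By Nelson's estimate, the densities converge in every $L^r(\g_\T)$ to that of the measure $\mu^f$ proportional to $e^{-V_\Ld-U+\phi(f)}\g_\T$.

\smallskip
\emph{Step 2: The coupling.}
Let $\mathcal N_n(\phi)=\ind_\Ld\wick{\nabla P(\Pi_n\phi)}+DU(\Pi_n\phi)-f$, and let $W$ be a cylindrical Wiener process on $L^2(\T)$. Consider
\[
d\phi=-\big(L\phi+\Pi_n\mathcal N_n(\phi)\big)dt+\sqrt2\,dW,\qquad dX=-LX\,dt+\sqrt2\,dW .
\]
On the range of $\Pi_n$, the first equation is a finite-dimensional gradient diffusion with a confining potential. On the other modes the two equations agree. Take jointly stationary solutions for $t\in\R$, with marginals $\mu_n$ and $\g_\T$. Then $v=\phi-X$ satisfies $v=\Pi_nv$ and
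\begin{equation}\label{veq}
(\partial_t+L)v=-\Pi_n\mathcal N_n(\phi),\qquad v(t)=-\int_{-\infty}^te^{-(t-t')L}\Pi_n\mathcal N_n(\phi(t'))\,dt' .
\end{equation}
All moments of $\|\mathcal N_n(\phi)\|_{H^{-1/4}}$ are bounded uniformly in $n$ under $\g_\T$, and hence under $\mu_n$. Since $\|e^{-tL}\|_{H^{-1/4}\to H^{3/2}}\le Ct^{-7/8}e^{-t/2}$, we get
\begin{equation}\label{crude}
\sup_n\E\big[\|\mathcal N_n(\phi)\|_{H^{-1/4}}^r+\|v\|_{H^{3/2}}^r\big]<\infty\qquad\text{for all }r<\infty.
\end{equation}
This bound depends on $\Ld$, $\T$ and $U$. We use only its finiteness.

\smallskip
\emph{Step 3: A local energy inequality.}
Let $k\ge1$ be an integer, $F(y)=(1+|y|^2)^k$ and $q=p+2k-2$. It suffices to treat these values of $q$. By the assumption on $P$,
\begin{equation}\label{coer}
\nabla^2F\ge2\,\mathrm{Id},\qquad y\cdot\nabla F(y)\ge0,\qquad \nabla P(y)\cdot\nabla F(y)\ge c|y|^q-C .
\end{equation}
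Fix $x\in\Ld^{(3)}$ and set
\[
\mathcal E_n(a)=1+\E\int_{B(x,a)}\big(|\nabla v|^2+|v|^q\big).
\]
Let $1\le a<b\le2$ and $\delta=b-a$. Choose cut-offs $\chi,\wt\chi$ with values in $[0,1]$, supported in $B(x,b)$, with $j$-th derivatives $O(\delta^{-j})$, such that $\chi=1$ on $B(x,a)$ and $\wt\chi=1$ on the support of $\chi$.

By stationarity, $\frac d{dt}\E\int\chi F(v)=0$. Since $H^{3/2}$ is an algebra, \eqref{crude} shows that the projection $\Pi_n$ in \eqref{veq} can be removed from the resulting identity, with an error $o(1)$ as $n\to\infty$. The function $DU$ vanishes on $\Ld$. Expanding the Wick polynomial, we obtain
\begin{align*}
&\E\int\chi\Big(\nabla^2F(v)[\nabla v,\nabla v]+\big(v+\nabla P(v)\big)\cdot\nabla F(v)\Big)\\
&\qquad=\E\int\big(F(v)\Delta\chi+\chi f\cdot\nabla F(v)\big)-\sum_{\alpha\ne0}\frac1{\alpha!}\E\int\wick{(\Pi_nX)^\alpha}\,y_\alpha+o(1),
\end{align*}
where $y_\alpha=\chi\,\partial^\alpha\nabla P(v)\cdot\nabla F(v)$. By \eqref{coer}, the left-hand side is at least $c\,\mathcal E_n(a)-C$. The first term on the right is at most $C\delta^{-2}\mathcal E_n(b)^{2k/q}$. Here $2k<q$, because $p>2$.

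The function $y_\alpha$ is $\chi$ times a polynomial in $\wt\chi v$ of degree at most $q-1$. Put $s=q^{-2}$, $\frac1{r_1}=\frac s2+\frac{1-s}q$ and $r=r_1/(q-1)$, and note that $r>1$. By \eqref{interp} and \eqref{prod},
\[
[\wt\chi v]_{s,r_1}\le C\delta^{-s}\mathcal E_n(b)^{1/r_1},\qquad [y_\alpha]_{s,r}\le C\delta^{-2}\mathcal E_n(b)^{1/r}.
\]
The Fourier coefficients of the covariance of $\wick{(\Pi_nX)^\alpha}$ are dominated by those of $\alpha!\,G_\T(\cdot)^{|\alpha|}$. So \eqref{hyp} holds uniformly in $n$ and $\T$, and Lemma~\ref{LEM:pair} applies.

Let $\mathcal E=\limsup_n\mathcal E_n$ and $\vartheta=\max(2k/q,1/r)<1$. We have shown that
\begin{equation}\label{cacc}
\mathcal E(a)\le C(b-a)^{-2}\,\mathcal E(b)^\vartheta ,
\end{equation}
with $C$ independent of $\Ld$, $\T$, $U$ and $f$. The numbers $e_j=\log\mathcal E(2-2^{-j})$ are bounded, by \eqref{crude}, and satisfy $e_j\le C(1+j)+\vartheta e_{j+1}$. Hence $\log\mathcal E(1)\le C\sum_{j\ge0}(1+j)\vartheta^j$, which is a bound independent of the boundary condition.

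\smallskip
\emph{Step 4: Passage to the limit.}
Take $f=0$. Let $n\to\infty$, then let $U$ run through an approximating sequence, and finally let the side of $\T$ tend to infinity. At each stage, Step~3 makes the laws of $(X,v)$ tight in $H^{-1}(\Ld)\times L^2(\Ld^{(3)})$. The bound \eqref{KO} passes to limit points by lower semicontinuity. In the end, $X$ has law $\g$ on $\Ld$ and $X+v$ has law $\mu$ on $\Ld^{(3)}$. We extend $X$ to the plane by its conditional law.

For the last assertion we tilt the measure, as in \cite{HS}. For $f$ as in the statement and $0\le t\le1$, Step~3 gives $\mu^{tf}[\phi(f)]\le C$, because $X$ is centred. Thus
\[
\log\mu^0[e^{\phi(f)}]=\int_0^1\mu^{tf}[\phi(f)]\,dt\le C,
\]
and Fatou's lemma transfers this bound to $\mu$.
\end{proof}

\begin{corollary}\label{COR:Wick}
Let $\mu$ be Gibbs in $\Ld$, let $\phi$ have law $\mu$, and let $x\in\Ld^{(10)}$. Let $\K_1,\dots,\K_m\in\Sy^0$ have smooth kernels and range $3$, and let $g$ be deterministic with $|g|\le1$. Let $y$ be a random function supported in $B(x,1)$, which may depend on $\phi$. Then, for any components $a_1,\dots,a_m$ and any $s>0$,
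\[
\E\Big|\int g\,y\;\wick{\K_1\phi^{a_1}\cdots\K_m\phi^{a_m}}\Big|\le C\,[y]_{s,2}.
\]
\end{corollary}

\begin{proof}
Enlarge the probability space so that $\phi=X+v$ on $\Ld^{(3)}$, as in Proposition~\ref{PROP:KO}. Let $\wt v$ be $v$ times a cut-off which equals one on $B(x,5)$ and is supported in $B(x,6)$. On $B(x,1)$, the Wick product is the sum over $I\subset\{1,\dots,m\}$ of
\[
\wick{\prod_{i\in I}\K_iX^{a_i}}\ \prod_{i\notin I}\K_i\wt v^{a_i}.
\]
The fields $\K_iX$ satisfy \eqref{log}, because $\K_iG\K_j^*\in\Sy^{-2}$. The operators $\K_i$ are bounded on $H^1$ and on $L^q$. So, by \eqref{KO} and \eqref{interp}, for every $r>2$ there is $s'>0$ with $[\K_i\wt v]_{s',r}\le C$. By \eqref{prod}, $[y\prod_{i\notin I}\K_i\wt v^{a_i}]_{s',3/2}\le C[y]_{s,2}$ for small $s'>0$. Now apply Lemma~\ref{LEM:pair}.
\end{proof}

\section{Translation invariance}\label{SEC:trans}

\subsection{A deformation adapted to the free field}

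Fix $\psi_0\in C_c^\infty(B_2)$ with $\psi_0=1$ on $B_1$. For $R\ge4$, put
\[
\psi=\psi_0(\cdot/R),\qquad\psi'=\partial_1\psi,\qquad Y=\psi\,\partial_1\in\Sy^1 .
\]
Then $Y^*=-Y-\psi'$. The failure of $Y$ to preserve $\g$ is measured by
\[
\Sigma=LY+Y^*L=[L,Y]-\psi'L\in R^{-1}\Sy^2 .
\]
This is a symmetric differential operator with coefficients supported in $\{R\le|x|\le2R\}$.

Let $K$ be convolution with $\zeta G$, where $\zeta\in C_c^\infty(B_1)$ is radial and equals one near the origin. Then $LK=KL=1-\mathcal R$, where $\mathcal R$ is convolution with an even function in $C_c^\infty(B_1)$. In particular, $K\in\Sy^{-2}$. Define
\[
A=Y+Y',\qquad Y'=-\tfrac12K\Sigma\in R^{-1}\Sy^0 .
\]
Then $A\phi=\partial_1\phi$ on $B_{R-1}$, and $A\phi=0$ for $|x|>2R+1$. The point of the definition is that
\begin{equation}\label{M}
M:=LA+A^*L=\tfrac12(\mathcal R\Sigma+\Sigma\mathcal R)\in R^{-1}\Sy^{-\infty},\qquad AG+GA^*=GMG .
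\end{equation}
The kernel of $M$ is smooth and compactly supported.

Consider the polynomials in $\phi$ whose kernels are smooth and compactly supported; $V_{\Ld,\eps}$ is one of them. Let $\mathcal C$ be the algebra of smooth functions of finitely many such polynomials, with derivatives of polynomial growth. It contains $e^{-V_{\Ld,\eps}}$, because $V_{\Ld,\eps}$ is bounded below. The formula $\A F(\phi)=DF(\phi)[A\phi]$ defines a derivation of $\mathcal C$. We claim that
\begin{equation}\label{IBP0}
\g[\A F]=\g[FQ],\qquad Q=\tfrac12\wick{\langle\phi,M\phi\rangle}.
\end{equation}
For $F=e^{i\phi(f)}$, both sides equal $-\frac12\langle f,GMGf\rangle\g[F]$, by \eqref{M}. This gives \eqref{IBP0} for cylinder functions. It extends to $\mathcal C$ by approximating the kernels by finite sums of tensor products.

Let $\Ld\supset B_{2R+20}$, and let $\mu$ be a measure of the form \eqref{ext}. Let $\mu_\eps$ be defined in the same way, with $V_{\Ld,\eps}$ in place of $V_\Ld$. Since $\A U=0$, \eqref{IBP0} gives
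\begin{equation}\label{IBP}
\mu_\eps[\A F]=\mu_\eps[FS]\quad\text{for }F\in\mathcal C,\qquad\text{where }S=Q+\A V_{\Ld,\eps}.
\end{equation}

\subsection{The cost of the deformation}

\begin{proposition}\label{PROP:S}
The polynomial $S$ depends only on the field in $\{|x|\ge R-4\}$. Moreover,
\[
\limsup_{\eps\to0}\mu_\eps[S^2]\le C,
\]
with $C$ independent of $R$, $\Ld$ and $U$.
\end{proposition}

\begin{proof}
By \eqref{IBP}, $\mu_\eps[S^2]=\mu_\eps[\A Q+\A^2V_{\Ld,\eps}]$.

\smallskip
\emph{Step 1: Derivatives of the interaction.}
Let $\K_0$ be convolution with $\rho_\eps$, and define
\[
\K_{j+1}=\K_jA-Y\K_j=[\K_j,Y]+\K_jY',\qquad j=0,1 .
\]
Then $\K_j\in R^{-j}\Sy^0$, and $\K_j$ has a smooth kernel and range $j+1$. The fields $u_j=\K_j\phi$ satisfy $\A u_j=u_{j+1}+Yu_j$. For $j=1,2$, the field $u_j$ vanishes at distance more than $j+1$ from $\{R\le|x|\le2R\}$.

Let $\mathsf P$ be the polynomial with $\mathsf P(u_0)=\wick{P(u_0)}$. Its coefficients do not depend on $x$. The terms containing $Yu_j$ therefore combine into total derivatives, and integration by parts gives
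\begin{align}
\A V_{\Ld,\eps}&=\int\Big(\nabla\mathsf P(u_0)\cdot u_1-\psi'\,\mathsf P(u_0)\Big),\label{AV}\\
\A^2V_{\Ld,\eps}&=\int\Big(\nabla^2\mathsf P(u_0)[u_1,u_1]+\nabla\mathsf P(u_0)\cdot(u_2-2\psi'u_1)+\partial_1(\psi\psi')\,\mathsf P(u_0)\Big).\label{AAV}
\end{align}
The first assertion follows from \eqref{AV} and \eqref{M}.

\smallskip
\emph{Step 2: Wick ordering.}
Let $c_{ij}(x)=(\K_iG\K_j^*)(x,x)$, so that $\g[u_i^a(x)u_j^b(x)]=\delta_{ab}c_{ij}(x)$. With $\Delta P$ denoting the Laplacian of $P$ on $\R^N$, Wick's theorem gives
\begin{align*}
\nabla\mathsf P(u_0)\cdot u_j&=\wick{\nabla P(u_0)\cdot u_j}+c_{0j}\,\wick{\Delta P(u_0)},\\
\nabla^2\mathsf P(u_0)[u_1,u_1]&=\wick{\nabla^2P(u_0)[u_1,u_1]}+2c_{01}\,\wick{\nabla\Delta P(u_0)\cdot u_1}\\
&\qquad+c_{01}^2\,\wick{\Delta^2P(u_0)}+c_{11}\,\wick{\Delta P(u_0)} .
\end{align*}
The functions $c_{11}$ and $c_{02}$ may diverge as $\eps\to0$, but only their sum appears in \eqref{AAV}. By the definition of $\K_{j+1}$ and \eqref{M},
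\[
c_{i+1,j}+c_{i,j+1}=(\K_iGMG\K_j^*)(x,x)-Yc_{ij},
\]
and $\K_iGMG\K_j^*\in R^{-1-i-j}\Sy^{-\infty}$. Since $c_{00}$ is constant, the cases $(i,j)=(0,0)$ and $(0,1)$ give in turn
\[
|c_{01}|\le CR^{-1},\qquad|\nabla c_{01}|\le CR^{-2},\qquad|c_{11}+c_{02}|\le CR^{-2}.
\]
It follows that $\A^2V_{\Ld,\eps}$ is a sum of a bounded number of terms
\begin{equation}\label{terms}
R^{-2}\int_{B_{2R+3}}g\;\wick{\K^{(1)}\phi^{a_1}\cdots\K^{(m)}\phi^{a_m}},
\end{equation}
where $0\le m\le p$, $|g|\le C$, and each $\K^{(i)}$ is one of $\K_0$, $R\K_1$, $R^2\K_2$.

\smallskip
\emph{Step 3: Estimates under $\mu$.}
Split \eqref{terms} by a smooth partition of unity into $O(R^2)$ pieces, each supported in a disc of radius one. Corollary~\ref{COR:Wick} gives $\mu[|\A^2V_{\Ld,\eps}|]\le C$.

Next, $\A Q=\langle\phi,MA\phi\rangle=\langle\phi,M'\phi\rangle$, where
\[
M'=\tfrac12\big([M,Y]-\psi'M\big)+MY'\in R^{-2}\Sy^{-\infty}.
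\]
This operator has range $2$, and its kernel is supported in $B_{2R+3}\times B_{2R+3}$. By Proposition~\ref{PROP:KO}, the local $H^{-1}$ norms of $\phi$ have uniformly bounded second moments in this region. Since $\|M'\|_{H^{-1}\to H^1}\le CR^{-2}$, the same partition of unity gives $\mu[|\A Q|]\le C$.

Finally, for fixed $R$, the terms \eqref{terms} are bounded in $L^2(\g)$ uniformly in $\eps$, by \eqref{log}. Hence so is $\A S$. The density of $\mu_\eps$ converges to that of $\mu$ in $L^2(\g)$. Therefore $\mu_\eps[\A S]-\mu[\A S]\to0$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{THM:trans}}

By Subsection~\ref{SUB:Markov}, we may assume that $\mu$ has the form \eqref{ext} with $\Ld=B_R$. After a rotation, $z$ is parallel to the first axis. Let
\[
n=\lfloor\log_4(R/r)\rfloor-2,\qquad R_j=4^jr,\quad1\le j\le n .
\]
Then $2R_n+20\le R$. Let $\A_j$ and $S_j$ be the objects constructed above at scale $R_j$.

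For $i<j$ we have $2R_i+1<R_j-4$, so $\A_iS_j=0$. By \eqref{IBP}, $\mu_\eps[S_iS_j]=0$. Let $F$ be a smooth cylinder function with bounded derivatives and $|F|\le1$, whose test functions are supported in $B_{2r}$. Then $\A_jF=DF[\partial_1\phi]$ for every $j$. Averaging \eqref{IBP} over $j$ and using Proposition~\ref{PROP:S}, we find
\[
\big|\mu\big[DF[\partial_1\phi]\big]\big|\le\limsup_{\eps\to0}\Big(\frac1{n^2}\sum_{j=1}^n\mu_\eps[S_j^2]\Big)^{1/2}\le\frac C{\sqrt n}.
\]
Now let the test functions of $F$ be supported in $B_r$, and put $F_t(\phi)=F(\phi(\cdot+te_1))$ for $|t|\le r$. Since $\partial_tF_t=DF_t[\partial_1\phi]$, we obtain $|\mu[F_t]-\mu[F]|\le C|t|/\sqrt n$. Such functions $F$ determine the norm $\|\cdot\|_{B_r}$, and the theorem follows. \qed

\section{Reflection invariance and positivity}\label{SEC:refl}

We write $H_O(\mu|\mu')$ for the relative entropy on $\F_O$. We use its monotonicity in the $\sigma$-algebra, its joint convexity, the chain rule, its superadditivity when $\mu'$ is a product measure, and Pinsker's inequality.

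\subsection{Relative entropy of two boundary conditions}

\begin{proposition}\label{PROP:ent}
Let $\Ld$ be a square of side $\ell\ge1$. If $\mu$ and $\mu'$ are Gibbs in the concentric square of side $\ell+40$, then
\[
H_\Ld(\mu|\mu')\le C\ell^{3/2}.
\]
\end{proposition}

\begin{proof}
Let $D$ be the concentric square of side $\ell+4$, and let $D^+$ be its $\frac12$-neighbourhood. Gluing the two couplings of Proposition~\ref{PROP:KO} along $X$, we realise $\mu$ and $\mu'$ as $\phi=X+v$ and $\phi'=X+v'$.

Let $\eta$ be a cut-off with bounded gradient, equal to one within distance $\frac12$ of $\partial D$ and supported within distance $1$ of $\partial D$. Put $w=\eta(v'-v)$, and let $w_0$ be the $H^1$-orthogonal projection of $w$ onto $H^1_0(D)$. Then $w=0$ on $\Ld$, and \eqref{KO} gives
\begin{equation}\label{w}
\E\|w_0\|_{H^1}^2\le\E\|w\|_{H^1}^2\le C\ell .
\end{equation}
For $f\in C_c^\infty(D^+)$, we have $\phi'-\phi=w$ near the support of $f-LG_Df$. By \eqref{dec} and mollification, it follows that almost surely
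\begin{equation}\label{hh}
h_D(\phi')=h_D(\phi)+w-w_0\quad\text{on }D^+ .
\end{equation}

Freeze $\phi$, $\phi'$ and $w$, and let $\mu_D^\phi+w$ be the image of $\mu_D^\phi$ under the shift by $w$. By \eqref{hh} and the Cameron--Martin formula,
\begin{equation}\label{CM}
\begin{split}
H_{D^+}\big(\mu_D^\phi+w\,\big|\,\mu_D^{\phi'}\big)&=\mu_D^\phi\big[V_D(\cdot+w)-V_D+\langle X_D,w_0\rangle_{H^1}\big]\\
&\qquad+\tfrac12\|w_0\|_{H^1}^2+\log\frac{Z_D(\phi')}{Z_D(\phi)} .
\end{split}
\end{equation}
The expectation is finite, because $e^{-V_D}$ and the $H^{-1/2}$ norms of the Wick powers in \eqref{shift} belong to $L^2(\g_D^\phi)$ for almost every $\phi$.

Formula \eqref{CM} also holds with $(\phi',w,w_0)$ replaced by $(\phi,tw_0,tw_0)$, $t\in\R$. Its right-hand side is then a non-negative polynomial in $t$ which vanishes at $t=0$. The linear coefficient must vanish, so
\[
\mu_D^\phi\big[\langle X_D,w_0\rangle_{H^1}\big]=-\mu_D^\phi\Big[\int_D\wick{\nabla P}\cdot w_0\Big].
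\]
Add to \eqref{CM} the formula with $\phi$ and $\phi'$ exchanged. The partition functions cancel. Since entropies are non-negative and $w=0$ on $\Ld$, we get
\begin{align*}
H_\Ld(\mu_D^\phi|\mu_D^{\phi'})\le\|w_0\|_{H^1}^2&+\mu_D^\phi\Big[V_D(\cdot+w)-V_D-\int_D\wick{\nabla P}\cdot w_0\Big]\\
&+\mu_D^{\phi'}\Big[V_D(\cdot-w)-V_D+\int_D\wick{\nabla P}\cdot w_0\Big].
\end{align*}
By joint convexity, $H_\Ld(\mu|\mu')$ is at most the expectation of the right-hand side. By symmetry, it suffices to estimate the first bracket.

Given $(\phi,\phi',w)$, sample $\wt\phi$ from $\mu_D^\phi$. Then $\wt\phi$ has law $\mu$. Corollary~\ref{COR:Wick} applies to its Wick powers, by taking each $\K_i$ to be convolution with $\rho_\eps$ and using Fatou's lemma. Let $(\chi_x)_{x\in\mathbb Z^2}$ be a smooth periodic partition of unity with $\chi_x$ supported in $B(x,1)$.

By \eqref{shift}, $V_D(\wt\phi+w)-V_D(\wt\phi)$ is a sum of pairings of $\ind_D\wick{\wt\phi^\alpha}/\alpha!$ with the functions $y=\chi_x(\partial^\alpha P(w)-\partial^\alpha P(0))$. Only $O(\ell)$ of these are non-zero. Each satisfies $[y]_{s,2}\le C$ for some $s>0$, by \eqref{KO}, \eqref{prod} and \eqref{interp}. Hence
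\[
\E|V_D(\wt\phi+w)-V_D(\wt\phi)|\le C\ell .
\]
For the remaining term, take $y=\chi_xw_0$ for the $O(\ell^2)$ relevant points $x$. By the Cauchy--Schwarz inequality and \eqref{w},
\[
\E\Big|\int_D\wick{\nabla P(\wt\phi)}\cdot w_0\Big|\le C\sum_x\big(\E\|w_0\|_{H^1(B(x,1))}^2\big)^{1/2}\le C\ell^{3/2}.\qedhere
\]
\end{proof}

\subsection{Folding along a line}

We write points as $(t,x)$ and let $\theta(t,x)=(-t,x)$. We denote by $\F_t$ and $\F_{[s,t]}$ the $\sigma$-algebras of the line $\{t\}\times\R$ and of the strip $[s,t]\times\R$.

We need the ground state of the Hamiltonian with interaction restricted to a bounded interval $J$; see \cite[Chapter V]{Sim}. It provides a number $E_J$ and an $\F_0$-measurable function $\Omega\ge0$, with time translates $\Omega_t$, such that
\begin{equation}\label{pi}
d\pi=e^{(t-s)E_J}\,\Omega_s\,e^{-V_{[s,t]\times J}}\,\Omega_t\,d\g\quad\text{on }\F_{[s,t]}
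\end{equation}
defines a consistent family of probability measures. This holds for every $N$. Indeed, the transfer semigroup is symmetric and positivity preserving, and for large times it maps $L^2$ to $L^4$, by hypercontractivity and Nelson's estimate. Gross's theorem \cite{Gro} then gives a non-negative ground state.

By \eqref{pi}, the measure $\pi$ is invariant under $\theta$ and under translations in $t$. It is Markov in $t$, and it is Gibbs in every rectangle contained in $\R\times J$.

\begin{proposition}\label{PROP:fold}
Let $\mu$ be a translation invariant Gibbs measure, let $T\ge1$, and let $n\ge1$ be an integer. Put $D=B_{T/3}$. There are probability measures $\wt\nu$ and $\kappa$ on $\F_D$ such that:
\begin{enumerate}
\item[(a)] $\wt\nu$ is invariant and reflection positive with respect to $\theta$;
\item[(b)] $\wt\nu=\mu$ on $\F_{D\cap\{t>0\}}$;
\item[(c)] $\kappa$ is Gibbs in $D$, and $H_D(\wt\nu|\kappa)\le CT^{3/2}n^{-1/2}$.
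\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Choice of a strip.}
Let $\ell=nT$ and $\Ld=(0,\ell)^2$, and let $\pi$ be given by \eqref{pi} with $J=[-20,\ell+20]$. By Proposition~\ref{PROP:ent},
\[
\mathcal H:=H_\Ld(\mu|\pi)\le C\ell^{3/2}.
\]
Let $f$ be the density of $\mu$ with respect to $\pi$ on $\F_\Ld$, and define $\nu=f\pi$ on $\F_{[0,\ell]}$. Then $\nu=\mu$ on $\F_\Ld$, and the relative entropy of $\nu$ with respect to $\pi$ is $\mathcal H$.

Let $a_j$, $b_j$ and $d_j$ be the relative entropies of $\nu$ with respect to $\pi$ on $\F_{[jT,(j+1)T]}$, $\F_{jT}$ and $\F_{[0,jT]}$, respectively. By the chain rule, $d_{j+1}-d_j$ is the mean relative entropy of the conditional laws of the $j$-th strip given $\F_{[0,jT]}$. Likewise, $a_j-b_j$ is the same quantity given $\F_{jT}$. For $\pi$, the two conditional laws coincide. Convexity therefore gives $a_j-b_j\le d_{j+1}-d_j$. Summing over $j$, and repeating the argument with time reversed, we obtain
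\[
\sum_{j=0}^{n-1}(a_j-b_j)\le\mathcal H,\qquad\sum_{j=0}^{n-1}(a_j-b_{j+1})\le\mathcal H .
\]
Hence there is $j$ with
\begin{equation}\label{good}
2a_j-b_j-b_{j+1}\le2\mathcal H/n .
\end{equation}
Translate this strip to $[0,T]\times\R$. This changes neither $\pi$ nor $\mu$.

\smallskip
\emph{Step 2: The folded measure.}
Let $g$ be the density of $\nu$ with respect to $\pi$ on $\F_{[0,T]}$, and put $g_0=\pi[g|\F_0]$ and $g_T=\pi[g|\F_T]$. On $\F_{[-T,T]}$, define
\[
d\wt\nu=\ind_{\{g_0>0\}}\frac{g\cdot\theta g}{g_0}\,d\pi,\qquad d\wt\pi=(\theta g_T)\,d\pi .
\]
The reflection acts trivially on $\F_0$, so the Markov property gives $\pi[\theta g|\F_{[0,T]}]=g_0$. Thus $\wt\nu$ is a $\theta$-invariant probability measure which equals $\nu$ on $\F_{[0,T]}$. For bounded $\F_{[0,T]}$-measurable $F$,
\[
\wt\nu[\overline F\,\theta F]=\pi\Big[\ind_{\{g_0>0\}}\,g_0^{-1}\big|\pi[Fg|\F_0]\big|^2\Big]\ge0 .
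\]
Moreover, by \eqref{good},
\begin{equation}\label{small}
H(\wt\nu|\wt\pi)=\wt\nu\big[\log g+\log\theta g-\log g_0-\log\theta g_T\big]=2a_j-b_j-b_{j+1}\le2\mathcal H/n .
\end{equation}

\smallskip
\emph{Step 3: Choice of a disc.}
For $0\le i<n$, let $D_i$ be the disc of radius $T/3$ centred at $(0,(i+\frac12)T)$. Let $\mathcal O$ be the $\sigma$-algebra of the complement of these discs in $[-T,T]\times\R$. The density of $\wt\pi$ with respect to $\g$ is $\prod_ie^{-V_{D_i}}$ times an $\mathcal O$-measurable function. So under $\wt\pi$, given $\mathcal O$, the fields in the discs are independent with laws $\mu_{D_i}^\phi$.

Put $\kappa_i=\int\mu_{D_i}^\phi\,d\wt\nu(\phi)$, which is Gibbs in $D_i$. The chain rule, superadditivity and joint convexity give
\[
H(\wt\nu|\wt\pi)\ge\sum_i\wt\nu\Big[H_{D_i}\big(\wt\nu(\,\cdot\,|\mathcal O)\,\big|\,\mu_{D_i}^\phi\big)\Big]\ge\sum_iH_{D_i}(\wt\nu|\kappa_i).
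\]
By \eqref{small}, some $i$ satisfies $H_{D_i}(\wt\nu|\kappa_i)\le2\mathcal H/n^2\le CT^{3/2}n^{-1/2}$. On the half-disc $D_i\cap\{t>0\}$ we have $\wt\nu=\nu=\mu$. Translating $D_i$ to the origin along the line $t=0$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{THM:main}}

Part (iii) follows from Proposition~\ref{PROP:KO}; see also \eqref{mom} below. Letting $R\to\infty$ in Theorem~\ref{THM:trans} shows that $\mu$ is translation invariant.

Fix $r\ge1$ and $T\ge3000r$, and let $\wt\nu$ and $\kappa$ be as in Proposition~\ref{PROP:fold}. With $z=(r,0)$, the disc $B_r+z$ lies in $D\cap\{t>0\}$, where $\wt\nu=\mu$. By Pinsker's inequality, $\wt\nu$ and $\kappa$ are close on both $B_r$ and $B_r+z$. By Theorem~\ref{THM:trans}, the laws of the field in these two discs under $\kappa$ are close to each other. Under $\mu$ they are equal. Hence
\[
\|\mu-\wt\nu\|_{B_r}\le CT^{3/4}n^{-1/4}+\frac{Cr}{\sqrt{\log(T/3r)}} .
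\]
Let $n\to\infty$ and then $T\to\infty$. On $\F_{B_r}$, the measure $\mu$ is thus a limit in total variation of $\theta$-invariant, reflection positive measures. Since $r$ is arbitrary, $\mu$ is $\theta$-invariant and reflection positive.

Isometries map Gibbs measures to Gibbs measures, so the same holds for the reflection in any line. This proves (ii). Reflections generate the group of isometries, which proves (i). \qed

\subsection{Proof of Corollary \ref{COR:main}}

Fix a square $\Ld$, and apply Proposition~\ref{PROP:ent} with one fixed choice of $\mu'$. The densities on $\F_\Ld$ of all measures which are Gibbs in the larger square are then uniformly integrable. So they form a relatively weakly compact subset of $L^1(\g)$. The densities of the form \eqref{DLR} form a closed convex set, which is therefore weakly closed. A diagonal argument now gives (i). It also follows that the set of Gibbs measures is non-empty, convex, and compact for convergence on local events. It has extreme points by the Krein--Milman theorem.

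Let $\mu$ be extremal. Conditioning a Gibbs measure on an event of $\bigcap_R\F_{\{|x|>R\}}$ gives a Gibbs measure, by the Markov property. So this $\sigma$-algebra is $\mu$-trivial. By the backward martingale theorem, $\mu$ is mixing under translations.

Put $|f|_*=\sup_x(1+|x|)^3|f(x)|$. The exponential bound of Proposition~\ref{PROP:KO} and a partition of unity give $\|\phi(f)\|_{L^n(\mu)}\le Cn|f|_*$. Hence
\begin{equation}\label{mom}
\big|\mu[\phi(f_1)\cdots\phi(f_n)]\big|\le C^n\,n!\prod_{i=1}^n|f_i|_* .
\end{equation}
This implies temperedness and the growth condition of \cite{OS}. The moments are symmetric. Their Euclidean invariance and reflection positivity follow from Theorem~\ref{THM:main}, and their clustering follows from mixing. \qed

\end{document}
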